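\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}

\begin{document}

\title{Relaxation of 2D Euler flows with conservative transport noise\\ to dipoles and jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
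\maketitle

\begin{abstract}
We perturb the 2D Euler equations on the torus by smooth random transport, which acts at Poisson times and is stopped so that the kinetic energy is unchanged. The amplitude and the rate of the perturbation may be arbitrarily small, and the energy and all Casimirs are conserved along every trajectory. If the noise has infinite mean enstrophy, we prove that for every bounded initial vorticity the solution converges almost surely, outside a set of times of density zero, to the set of Shnirelman's maximally mixed steady states. Each of these states is a single vortex dipole or a parallel jet. For a fixed noise with wave numbers at most $N$, the asymptotic fraction of time spent away from these states is $O(N^{-2})$.
\end{abstract}

\section{Introduction}

We work on $\T^2=\R^2/(2\pi\Z)^2$ with the normalized Lebesgue measure. Write $\Z^2_0=\Z^2\setminus\{0\}$ as a disjoint union $\Z^2_+\cup(-\Z^2_+)$, put $k^\perp=(k_2,-k_1)$, and let
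$$\sigma_k(x)=\sqrt2\,\frac{k^\perp}{|k|}\cos(k\cdot x)\quad(k\in\Z^2_+),\qquad
\sigma_k(x)=\sqrt2\,\frac{k^\perp}{|k|}\sin(k\cdot x)\quad(k\in-\Z^2_+).$$
For $\nu>0$ and an integer $N\ge1$, let $I_N=\{k\in\Z^2_0:|k|\le N\}$ and $\theta_N^2=4\nu/\#I_N$.

Building on a result of Galeati \cite{Gal} for linear equations, Flandoli, Galeati and Luo \cite{FGL} proved that the solutions of
\begin{equation}\label{SEE}
\d\xi+u\cdot\nabla\xi\,\d t+\theta_N\sum_{k\in I_N}\sigma_k\cdot\nabla\xi\circ\d W^k=0,\qquad \xi=\operatorname{curl}u,
\end{equation}
converge as $N\to\infty$ to the solution of the Navier--Stokes equations with viscosity $\nu$. They deduced that this noise mixes the vorticity. They also stressed that it preserves the enstrophy but not the kinetic energy, which it tends to remove. Later works obtained rates of convergence \cite{FGL2}, exponential mixing for regularized equations \cite{LTZ} and, for rough noise, uniqueness \cite{CM,BG} and anomalous dissipation of enstrophy \cite{GLP}. In all of them the noise is free to change the energy.

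A two-dimensional ideal fluid keeps its energy, so its vorticity cannot be mixed completely. In simulations on the torus the enstrophy escapes to small scales, while the energy gathers in a pair of opposite vortices or in a parallel jet \cite{YMC}. The explanation of this behavior has been a central problem since Onsager \cite{Ons}. Miller \cite{Mil} and Robert and Sommeria \cite{RS} predicted the final state by maximizing an entropy. Shnirelman \cite{Shn} proposed a more general principle: the vorticity is mixed until no further mixing is compatible with the conservation of energy. He proved that such \emph{minimal flows} exist and are steady; see also Dolce and Drivas \cite{DD}.

These theories describe the candidates for the final state, but they do not show that the dynamics leads there. Relaxation is known for very smooth perturbations of special steady states \cite{BM,IJ}, and it has been studied for dissipative modifications of the equations \cite{CPR,EHS}. Far from equilibrium, generic growth of norms is known \cite{AS}, but not the shape of the solution; we refer to \cite{DE} for a survey. For the unperturbed equations, relaxation to minimal flows certainly fails for some data, since there are other steady states.

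In statistical mechanics, a standard substitute for an ergodic hypothesis is to add to the Hamiltonian dynamics a weak noise which respects the conservation laws, as Olla, Varadhan and Yau \cite{OVY} did for particle systems. For Galerkin truncations of the Euler equations, a randomization which conserves energy and enstrophy was studied in \cite{AMM}. For the full equations, the usual stochastic models preserve either the energy or the Casimirs \cite{DH}. We know of no relaxation theorem for general data under a perturbation which preserves both.

The purpose of this paper is to prove such a theorem. At the rings of a Poisson clock we stir the fluid with the noise of \eqref{SEE}, together with an independent copy of it for $N=1$. We keep the stirring up to the last instant at which the energy has its initial value. Between these kicks the vorticity solves the Euler equations. Each kick is a smooth area-preserving diffeomorphism, and the rule which stops it looks only at the energy. Our main result, Theorem \ref{thm-main}, states that for every bounded initial vorticity, almost surely,
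$$\limsup_{t\to\infty}\frac1t\,\Big|\big\{s\le t:\ \xi_s\text{ is at distance at least $\eps$ from the minimal flows}\big\}\Big|\le\frac{C_\eps}{\E N^2}.$$
Here $N$ may be fixed, or drawn anew at each kick. The right-hand side vanishes if $\E N^2=\infty$, for instance if the noise has on average the $k^{-3}$ energy spectrum of the enstrophy cascade. Theorem \ref{thm-shape} shows that every minimal flow is a dipole or a jet. Thus Shnirelman's principle and the observed shape of the final state both hold for the perturbed dynamics, with no smallness, symmetry or genericity assumption on the datum.

The main difficulty is that nothing is dissipated. The enstrophy sent to small scales is still there, and the Euler flow or the selection of the kicks might bring it back. We measure its progress with the functional
$$Q(\xi)=\sum_{l\in\Z^2_0}\log\Big(1+\frac R{|l|}\Big)|\hat\xi(l)|^2,$$
and prove three estimates, uniformly in $R$. First, the Euler flow changes $Q$ at a bounded rate. This is a form of the exponential lower bounds on mixing of Crippa and De Lellis \cite{CDL} and L\'eger \cite{Leg}. Second, a kick raises $Q$ by a bounded amount on average, whatever $N$ is and however the kick is stopped. Third, away from the minimal flows a kick lowers $Q$ on average by a multiple of $\min(N^2,\log R)$. The third estimate combines the scaling limit of \cite{Gal,FGL} with a controllability argument.

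Section \ref{sec2} defines the dynamics and states the theorems. Section \ref{sec3} describes the minimal flows, Section \ref{sec4} contains the first two estimates, and Section \ref{sec5} completes the proof of the main theorem. Section \ref{sec6} gives consequences and lists what remains open.

\section{Setting and main results}\label{sec2}

All vorticities are real and have zero mean. We write $\<f,g\>=\int fg\,\d x$ and $\|\cdot\|$ for the $L^2$-norm. We denote by $\hat f(l)$ the Fourier coefficients and by $P_K$ the projection on the modes $0<|l|\le K$. A vorticity $\zeta$ has stream function $\psi=(-\Delta)^{-1}\zeta$, velocity $u^\zeta=(\partial_2\psi,-\partial_1\psi)$ and energy
$$\cE(\zeta)=\tfrac12\|u^\zeta\|^2=\tfrac12\|\zeta\|_{-1}^2,\qquad\|\zeta\|_{-1}^2=\sum_{l\in\Z^2_0}|l|^{-2}|\hat\zeta(l)|^2 .$$
Since
\begin{equation}\label{tail}
\|f\|_{-1}^2\le\|P_Kf\|^2+K^{-2}\|f\|^2,
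\end{equation}
the norm $\|\cdot\|_{-1}$ metrizes weak convergence on bounded subsets of $L^2$. For bounded data the Euler equations have a unique global solution \cite{Yud}. It conserves $\cE$ and is transported by area-preserving homeomorphisms.

For $\zeta\in L^\infty$, let $\cR(\zeta)$ be the set of its rearrangements, that is, of the functions with the same distribution. Let $\cC(\zeta)$ be the weak closure of $\cR(\zeta)$ in $L^2$. We use the following classical facts \cite{Ryf,Bur}, see also \cite{DD}. The set $\cC(\zeta)$ is convex and weakly compact, and it contains $0$. Its extreme points are the elements of $\cR(\zeta)$, and $\cR(\zeta)$ is strongly closed. If $\zeta'\in\cC(\zeta)$, then $\cC(\zeta')\subset\cC(\zeta)$ and $\|\zeta'\|_{L^p}\le\|\zeta\|_{L^p}$ for $1\le p\le\infty$.

Throughout the paper we fix $\nu,\lambda>0$, $\delta\ge0$ and a nonzero datum $\xi_0\in L^\infty$. We set $\cE_0=\cE(\xi_0)$, $Z=\|\xi_0\|^2$ and
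$$X=\{\zeta\in\cC(\xi_0):\cE_0\le\cE(\zeta)\le\cE_0+\delta\}.$$
This set is compact for $\|\cdot\|_{-1}$. The main case is $\delta=0$.

Let $\{B^k\}_{k\in I_1}$ and $\{W^k\}_{k\in\Z^2_0}$ be independent Brownian motions, and let
\begin{equation}\label{noise}
V^N_s=\theta_1\sum_{k\in I_1}\sigma_kB^k_s+\theta_N\sum_{k\in I_N}\sigma_kW^k_s .
\end{equation}
The Stratonovich equation $\d\Phi_s=V^N(\circ\,\d s,\Phi_s)$ generates a flow of smooth area-preserving diffeomorphisms \cite{Kun}. For a vorticity $\zeta$ we put $\rho_s=\zeta\circ\Phi_s^{-1}$.

\begin{definition}\label{def-kick}
Let $\tau$ be uniform on $[0,1]$ and independent of $V^N$. A kick of order $N$ replaces $\zeta\in X$ by $\rho_T$, where
\begin{itemize}
\item[\rm(a)] if $\delta=0$, then $T=\max\{s\le\tau:\cE(\rho_s)=\cE_0\}$;
\item[\rm(b)] if $\delta>0$, then $T=\tau$ when $\cE_0\le\cE(\rho_\tau)\le\cE_0+\delta$, and $T=0$ otherwise.
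\end{itemize}
\end{definition}

Rule (a) conserves the energy exactly. Rule (b) is the Metropolis rule for a microcanonical shell, as in \cite{Cre}. It has no built-in direction of time, because $\Phi_\tau$ and $\Phi_\tau^{-1}$ have the same law.

Let $t_1<t_2<\cdots$ be a Poisson process of rate $\lambda$, and let $N_1,N_2,\dots$ be random positive integers. The process $(\xi_t)_{t\ge0}$ starts from $\xi_0$, solves the Euler equations between the times $t_n$, and receives a kick of order $N_n$ at time $t_n$. The clock, the $N_n$, and the Brownian motions and uniform variables of the different kicks are all independent. By construction $\xi_t\in\cR(\xi_0)\cap X$ for all $t$. In particular every Casimir $\int f(\xi_t)\,\d x$ is constant, and smooth data remain smooth.

The noise \eqref{noise} satisfies $\E\|V_1^N\|^2=8\nu$, while $\E\|\nabla V^N_1\|^2$ is comparable to $\nu N^2$. We measure its mean enstrophy by
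$$\Lambda=\sup_{J\ge1}\ \liminf_{n\to\infty}\E\big[N_n^2\wedge J\big]\in[1,\infty].$$
If the $N_n$ have a common law, then $\Lambda=\E N_1^2$. Finally, let $\cE^*(\zeta)=\sup_{\cR(\zeta)}\cE$, and define the set of \emph{minimal flows} and its complement at distance $\eps$ by
$$\cM=\{\zeta\in\cC(\xi_0):\cE(\zeta)=\cE^*(\zeta)=\cE_0\},\qquad
X_\eps=\Big\{\zeta\in X:\inf_{\zeta'\in\cM}\|\zeta-\zeta'\|_{-1}\ge\eps\Big\}.$$

\begin{theorem}\label{thm-main}
For every $\eps>0$ there is a finite constant $C_\eps$, depending on $\xi_0,\nu,\lambda,\delta$ but not on the laws of the $N_n$, such that almost surely
\begin{equation}\label{main}
\limsup_{t\to\infty}\frac1t\int_0^t{\bf 1}_{X_\eps}(\xi_s)\,\d s\le\frac{C_\eps}{\Lambda}.
\end{equation}
If $\Lambda=\infty$, then almost surely there is a set $\cT\subset[0,\infty)$ of density one such that
\begin{equation}\label{main2}
\lim_{t\to\infty,\ t\in\cT}\ \inf_{\zeta\in\cM}\big\|u^{\xi_t}-u^\zeta\big\|_{C^\alpha}=0\qquad\text{for all }\alpha\in(0,1).
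\end{equation}
\end{theorem}

The next theorem describes the limit states. Part (i) says that $\cM$ is exactly the set of minimal flows in the sense of \cite{Shn}.

\begin{theorem}\label{thm-shape}
The set $\cM$ is nonempty and compact in $L^2$. Moreover:
\begin{itemize}
\item[\rm(i)] A function $\zeta\in\cC(\xi_0)$ of energy $\cE_0$ belongs to $\cM$ if and only if every $\zeta'\in\cC(\zeta)$ of energy $\cE_0$ is a rearrangement of $\zeta$.
\item[\rm(ii)] Every $\zeta\in\cM$ is a steady Euler flow, and $\zeta=F(\psi)$ with $F$ nondecreasing.
\item[\rm(iii)] After a translation, $\psi$ is even in $x_1$ and in $x_2$, and one of two cases occurs.

\emph{Dipole:} for $j=1,2$ we have $\partial_j\psi<0$ whenever $0<x_j<\pi$. Thus $\psi$ has one maximum, one minimum, two saddles, and no other critical point.

\emph{Jet:} $\psi$ depends on only one variable $x_j$, and $\partial_j\psi<0$ for $0<x_j<\pi$.
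\item[\rm(iv)] For all $l\in\Z^2_0$ we have $|\hat\zeta(l)|\le\max_{|k|=1}|\hat\zeta(k)|$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[\rm(i)] If $N_n\equiv N$, the noise is fixed and has finitely many modes, and the bound in \eqref{main} is $C_\eps N^{-2}$.
\item[\rm(ii)] We have $\Lambda=\infty$ for every deterministic sequence $N_n\to\infty$. We also have $\Lambda=\infty$ for the time-homogeneous choice $\P(N_n=j)\propto j^{-1-\gamma}$ with $0<\gamma\le2$. In this case the mean variance of the mode $k$ is comparable to $|k|^{-2-\gamma}$, although each kick is smooth. The value $\gamma=2$ gives the $k^{-3}$ energy spectrum.
\item[\rm(iii)] The theorem concerns the perturbed dynamics. It makes no claim about the case $\lambda=0$.
\end{itemize}
\end{remark}

Unless they are called absolute, constants $c,C>0$ may depend on $\xi_0,\nu,\lambda,\delta$. They never depend on $N$, on $R$, or on the state $\zeta$.

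\section{Minimal flows}\label{sec3}

We first show that the four gravest modes suffice to rearrange the vorticity. Let $\cG$ be the group generated by the flows of the shear fields $\sigma_k$, $k\in I_1$. The approximation of permutations by flows in the next proof is classical; see \cite{BrGa}.

\begin{lemma}\label{lem-dense}
For every vorticity $\zeta\in L^\infty$, the set $\{\zeta\circ g:g\in\cG\}$ is dense in $\cR(\zeta)$ for the $L^2$-norm. Consequently
$$\sup_{g\in\cG}\cE(\zeta\circ g)=\cE^*(\zeta),\qquad\inf_{g\in\cG}\cE(\zeta\circ g)=0.$$
\end{lemma}

\begin{proof}
Identify a measure-preserving bijection $g$ with the unitary operator $f\mapsto f\circ g$. Let $\bar\cG$ be the closure of $\cG$ in the unitary group, with the strong operator topology. It is a group, and convergence in measure of the maps implies convergence of the operators.

Let $\mathfrak h$ be the set of smooth functions whose Hamiltonian flow lies in $\bar\cG$. It is closed in $C^\infty$. By the Trotter and commutator formulas for smooth flows, it is a Lie algebra for the Poisson bracket. Its complexification contains $e^{ik\cdot x}$ for $|k|=1$, and
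$$\{e^{ik\cdot x},e^{il\cdot x}\}=\pm(k^\perp\cdot l)\,e^{i(k+l)\cdot x}.$$
Adding $(\pm1,0)$ repeatedly, we reach all modes $(j,\pm1)$. Adding $(0,\pm1)$, we then reach all $(j,j')$ with $j\ne0$. Finally $(0,j')=(1,j')+(-1,0)$. Hence $\mathfrak h=C^\infty$.

Consider a rectangle $(-2a,2a)\times(-a,a)$ formed by two adjacent squares of a grid, and the function $\phi=\cos(\frac{\pi x_1}{4a})\cos(\frac{\pi x_2}{2a})$ on it. For $0<y<1$, the level set $\{\phi=y\}$ is a periodic orbit of the Hamiltonian $\phi$, with a period $p(y)$ which is smooth in $y$. The map $x\mapsto-x$ commutes with the flow and has no fixed point on this orbit, so it coincides there with the flow over half a period. Take the Hamiltonian $f(\phi)$, extended by zero, where $f(0)=0$, $f'=\chi p/2$, and $\chi\in C_c^\infty(0,1)$. Its time-one map is $x\mapsto-x$ on $\{\chi(\phi)=1\}$, and the identity outside the rectangle. Letting $\chi\uparrow1$, we find that $\bar\cG$ contains a map which exchanges the two squares and fixes the others. So $\bar\cG$ realizes every permutation of the squares.

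Let $\zeta'\in\cR(\zeta)$, and let $\zeta_a,\zeta'_a$ be the averages of $\zeta,\zeta'$ on the squares. The decreasing rearrangement is a contraction in $L^2$. Sorting the values therefore gives a permutation which takes $\zeta_a$ to within $\|\zeta_a-\zeta\|+\|\zeta'_a-\zeta'\|$ of $\zeta_a'$. Letting $a\to0$ proves the density. The two identities follow because $\cE$ is weakly continuous and $0\in\cC(\zeta)$.
\end{proof}

Parts (i) and (ii) of Theorem \ref{thm-shape} are essentially contained in \cite{Shn,Bur,DD}. Part (iii) uses the method of polarization \cite{BS}.

\begin{proof}[Proof of Theorem \ref{thm-shape}]
(i) Let $\zeta\in\cM$. Then $\cE\le\cE_0$ on $\cC(\zeta)$. An element of $\cC(\zeta)$ of energy $\cE_0$ maximizes a strictly convex function, so it is an extreme point and hence a rearrangement of $\zeta$. Conversely, let $\cE(\zeta)=\cE_0$, and suppose that $\zeta''\in\cR(\zeta)$ has larger energy. For a suitable $t<1$, the function $t\zeta''\in\cC(\zeta)$ has energy $\cE_0$ and a smaller $L^2$-norm than $\zeta$, so it is not a rearrangement. This also shows that any minimizer of the $L^2$-norm on the weakly compact set $\cC(\xi_0)\cap\{\cE=\cE_0\}$ lies in $\cM$. Thus $\cM\ne\emptyset$.

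(ii) For $\zeta'\in\cR(\zeta)$ we have
$$0\ge\cE(\zeta')-\cE(\zeta)=\<\zeta'-\zeta,\psi\>+\cE(\zeta'-\zeta).$$
So $\zeta$ is the unique maximizer of $\<\cdot,\psi\>$ on $\cR(\zeta)$. By a theorem of Burton \cite[Theorem 5]{Bur}, such a unique maximizer is a nondecreasing function $F$ of $\psi$. If $\tilde F$ is a primitive of $F$, then $\zeta u^\zeta=(\partial_2,-\partial_1)\tilde F(\psi)$ is divergence free. Hence $\zeta$ is steady.

(iii) Fix $c\in\R$. Let $\zeta_e,\zeta_o$ be the even and odd parts of $\zeta$ under $x_1\mapsto2c-x_1$, and let $H_c=\{c<x_1<c+\pi\}$. We have $\cE(\zeta)=\cE(\zeta_e)+\cE(\zeta_o)$. Up to a constant factor, $\cE(\zeta_o)$ is the quadratic form of the Dirichlet Green function of $H_c$, which is strictly positive. Now replace $\zeta_o$ by the odd function equal to $|\zeta_o|$ on $H_c$. This only exchanges values of $\zeta$ at mirror points, so it gives a rearrangement. The energy strictly increases unless $\zeta_o$ has one sign on $H_c$. By maximality, $\zeta_o$ has one sign there.

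This sign is that of
$$\beta(c)=\int\zeta\sin(x_1-c)\,\d x=\int\zeta_o\sin(x_1-c)\,\d x,$$
and $\beta(c)=0$ if and only if $\zeta_o=0$. If $\beta(c)\neq0$, we apply Hopf's lemma to the odd part of $\psi\in C^1$. It shows that $\partial_1\psi(c,x_2)$ has the strict sign of $\beta(c)$ for every $x_2$.

After a translation, $\beta(c)=-A\sin c$ with $A\ge0$. If $A=0$, then $\zeta$ is invariant under all these reflections, so it does not depend on $x_1$. If $A>0$, then $\zeta$ is even in $x_1$, and $\partial_1\psi<0$ for $0<x_1<\pi$. The same alternative holds for $x_2$. Since $\zeta\ne0$, this proves (iii).

(iv) Use the translation of (iii), and suppose that $l_1\neq0$. By (ii) and (iii), $\zeta(\cdot,x_2)$ is a constant plus a positive superposition of the functions ${\bf 1}_{\{|x_1|<y\}}$, $0\le y\le\pi$. Since $|\sin(l_1y)/l_1|\le\sin y$, we obtain
$$\Big|\int\zeta\cos(l_1x_1)\,\d x_1\Big|\le\int\zeta\cos x_1\,\d x_1 .$$
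Integration in $x_2$ gives $|\hat\zeta(l)|\le\hat\zeta(1,0)$. The case $l_2\ne0$ is the same.

Finally, $\cM$ is weakly closed by Lemma \ref{lem-dense}, since each map $\zeta\mapsto\cE(\zeta\circ g)$ is weakly continuous. Its elements are uniformly bounded and monotone in each variable on half periods, so $\cM$ is bounded in $BV$. Hence it is compact in $L^2$.
\end{proof}

\section{A logarithmic Lyapunov functional}\label{sec4}

For an even function $q$ on $\Z^2_0$, put $Q_q(\zeta)=\sum_lq(l)|\hat\zeta(l)|^2$; we set $q(0)=0$. For $R\ge2$ let
$$J=\log(1+R),\qquad h(l)=\frac1{|l|},\qquad m(l)=\log\Big(1+\frac R{|l|}\Big),\qquad w(l)=\frac R{R+|l|},$$
and define
$$Q=Q_m,\qquad D_N(\zeta)=\sum_l(|l|\wedge N)^2\,w(l)\,|\hat\zeta(l)|^2 .$$
The derivative of $m$ with respect to $\log|l|$ is $-w$. Therefore
\begin{equation}\label{m1}
0\le m(l)-m(l')\le w(l)\log\frac{|l'|}{|l|}\qquad\text{for }1\le|l|\le|l'|.
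\end{equation}
We also have
\begin{equation}\label{m2}
J-\log|l|\le m(l)\le J,\qquad m(l)\le2J\,w(l).
\end{equation}
The last inequality follows from $w\ge1/2$ when $|l|\le R$, and from $m\le R/|l|\le 2w$ when $|l|\ge R$.

\subsection{The Euler flow}

The following bound is of the type proved in \cite{Leg}. We give a short proof based on the commutator of \cite{CET} and the heat kernel formula used in \cite{Joh}.

\begin{proposition}\label{prop-euler}
Let $\omega_t$ be a solution of the Euler equations with bounded vorticity. Then, with an absolute constant $C$,
$$|Q(\omega_t)-Q(\omega_0)|\le Ct\,\|\omega_0\|\,\|\omega_0\|_{L^4}^2 .$$
\end{proposition}

\begin{proof}
Frullani's formula gives $m(l)=\int_0^\infty e^{-y|l|}(1-e^{-yR})\frac{\d y}y$. By subordination, there is a probability measure $\mu$ on $(0,\infty)$ with $e^{-r}=\int e^{-vr^2}\mu(\d v)$ for $r\geq0$. Substituting $a=vy^2$, we obtain
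$$m(l)=\int_0^\infty e^{-a|l|^2}\kappa(a)\,\frac{\d a}a,\qquad0\le\kappa\le\tfrac12 .$$
Let $\mathsf H_a=e^{a\Delta}$. The equation gives $\frac{\d}{\d t}\<\omega,\mathsf H_a\omega\>=2\Pi_a$, where $\Pi_a=\<\nabla\mathsf H_a\omega,u\omega\>$. It is therefore enough to bound $\int_0^\infty|\Pi_a|\frac{\d a}a$ at a fixed time.

Since $\mathsf H_au$ is divergence free,
$$\Pi_{2a}=\big\<\nabla\mathsf H_a\omega,\ \mathsf H_a(u\omega)-\mathsf H_au\,\mathsf H_a\omega\big\>.$$
Differentiating $b\mapsto\mathsf H_{a-b}(\mathsf H_bu\,\mathsf H_b\omega)$, we find
$$\mathsf H_a(u\omega)-\mathsf H_au\,\mathsf H_a\omega=2\int_0^a\mathsf H_{a-b}\big((\nabla\mathsf H_b\omega\cdot\nabla)\mathsf H_bu\big)\,\d b .$$
Put $f_b=|\nabla\mathsf H_b\omega|$ and $U=\sup_{b>0}|\mathsf H_b\nabla u|$. Then $|\Pi_{2a}|\le2\int_0^a\int Uf_bf_{2a-b}\,\d x\,\d b$. The substitution $b'=2a-b$ and Hilbert's inequality give
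$$\int_0^\infty|\Pi_a|\frac{\d a}a\le2\int U\iint_{b<b'}\frac{f_bf_{b'}}{b+b'}\,\d b\,\d b'\,\d x\le\pi\int U\,\mathsf S^2\,\d x,\qquad\mathsf S^2=\int_0^\infty f_b^2\,\d b .$$
The maximal theorem gives $\|U\|\le C\|\nabla u\|=C\|\omega\|$, and the Littlewood--Paley inequality gives $\|\mathsf S\|_{L^4}\le C\|\omega\|_{L^4}$; see \cite{Ste}. Both norms of $\omega$ are conserved, and the claim follows.
\end{proof}

\subsection{The noise}

Let $a_{k,l}=k^\perp\cdot l/|k|$. We have $\theta_1^2=\nu$ and $\theta_N^2\le2\nu N^{-2}$. Pairing $k$ with $-k$, and using the invariance of $I_N$ under the rotation by $\pi/2$, we get
\begin{equation}\label{identities}
\theta_N^2\sum_{k\in I_N}(\sigma_k\cdot\nabla)^2=2\nu\Delta,\qquad
\theta_N^2\sum_{k\in I_N}a_{k,l}^2=2\nu|l|^2,
\end{equation}
and
\begin{equation}\label{identities2}
\sum_{k\in I_N}\big|\widehat{\sigma_k\cdot\nabla f}(l)\big|^2=\sum_{k\in I_N}a_{k,l}^2|\hat f(l+k)|^2 .
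\end{equation}
Thus $\rho_s=\zeta\circ\Phi_s^{-1}$ satisfies $\|\rho_s\|=\|\zeta\|$ and, in the sense of distributions,
\begin{equation}\label{ito}
\d\rho=2\nu\Delta\rho\,\d s-\theta_1\sum_{k\in I_1}\sigma_k\cdot\nabla\rho\,\d B^k-\theta_N\sum_{k\in I_N}\sigma_k\cdot\nabla\rho\,\d W^k .
\end{equation}
Define
\begin{align*}
\cA_Nq(l)&=\theta_N^2\sum_{k\in I_N}a_{k,l}^2\big(q(l+k)-q(l)\big),\\
\Gamma_k(\rho)&=\sum_la_{k,l}\big(m(l+k)-m(l)\big)\hat\rho(l)\hat\rho(-l-k).
\end{align*}
It\^o's formula and \eqref{identities}--\eqref{identities2} give
\begin{equation}\label{dQ}
\d Q(\rho)=\big(Q_{\cA_1m}(\rho)+Q_{\cA_Nm}(\rho)\big)\,\d s+\d M'+\d M .
\end{equation}
Here $M'$ and $M$ are continuous martingales, driven by the $B^k$ and by the $W^k$ respectively, and
\begin{equation}\label{bracket}
\d\<M'\>=\theta_1^2\sum_{k\in I_1}|\Gamma_k(\rho)|^2\,\d s,\qquad\d\<M\>=\theta_N^2\sum_{k\in I_N}|\Gamma_k(\rho)|^2\,\d s .
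\end{equation}
Indeed, the coefficient of $\d W^k$ is $-2\theta_N\<m(D)\rho,\sigma_k\cdot\nabla\rho\>$, where $m(D)$ is the Fourier multiplier with symbol $m$. Symmetrization under $l\mapsto-l-k$ shows that
$$2\Big\<m(D)\rho,\ e^{ik\cdot x}\frac{k^\perp}{|k|}\cdot\nabla\rho\Big\>=i\,\Gamma_k(\rho),$$
and \eqref{bracket} follows by taking real and imaginary parts. These computations are valid for smooth $\zeta$. They extend to $\zeta\in L^2$ by density, because for fixed $R$ and $N$ all the quadratic forms involved are continuous on $L^2$.

The next two lemmas show that the drift in \eqref{dQ} has a sign and controls the bracket.

\begin{lemma}\label{lem-drift}
There are absolute constants $C,c_0,N_*>0$ such that, for all $l\in\Z^2_0$,
$$\cA_Nh(l)\le C\nu N^2h(l)\quad(N\ge1),\qquad\cA_Nh(l)\le-c_0\nu(|l|\wedge N)^2h(l)\quad(N\ge N_*).$$
Consequently $Q_{\cA_Nm}(\rho)\le C\nu N^2\|\rho\|^2$ for all $N$, and $Q_{\cA_Nm}(\rho)\le-c_0\nu D_N(\rho)$ for $N\ge N_*$.
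\end{lemma}

\begin{proof}
For a unit vector $n$ and $z\in\R^2$, let $\varphi$ be the angle between them, and put
$$G(n,z)=\sin^2\varphi\,\Big(\frac1{2|n+z|}+\frac1{2|n-z|}-1\Big),$$
with the value $0$ at $z=0,\pm n$. Since $|\sin\varphi|\le|n\pm z|$, the function $G$ is bounded and continuous. As $z\to0$,
$$G(n,z)=\tfrac12|z|^2\sin^2\varphi\,(3\cos^2\varphi-1)+O(|z|^4).$$
In particular $|G|\le C(|z|^2\wedge1)$. With $n=l/|l|$ and $t=N/|l|$ we have
\begin{equation}\label{riemann}
\cA_Nh(l)=\frac{4\nu|l|}{\#I_N}\sum_{k\in I_N}G\Big(n,\frac{tk}N\Big).
\end{equation}
This proves the first bound.

Now consider $G(n,ty)/(t^2\wedge1)$ for $0<|y|\le1$. This function is uniformly bounded, and it extends to a jointly continuous function of $(n,t,y)$ with $t\in[0,\infty]$. Its value at $t=0$ is $\frac12|y|^2\sin^2\varphi\,(3\cos^2\varphi-1)$, and its value at $t=\infty$ is $-\sin^2\varphi$. Hence its average over the points $y=k/N$, $k\in I_N$, converges to its average $\bar G(t)$ over the unit disc, uniformly in $n$ and $t$. The function $\bar G$ is continuous on $[0,\infty]$, and we claim that it is negative.

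At $t=\infty$ this is clear. At $t=0$ it holds because $\sin^2\varphi\,(3\cos^2\varphi-1)$ has mean $-1/8$. For $0<t<\infty$ we use the Fourier series of the Poisson kernel, which gives
$$\frac1{2\pi}\int_0^{2\pi}\frac{\sin^2\varphi}{1+2r\cos\varphi+r^2}\,\d\varphi=\frac12\min(1,r^{-2})\le\frac12,\qquad r>0 .$$
By the Cauchy--Schwarz inequality, which is strict here, the mean of $\sin^2\varphi/|n\pm z|$ over the circle $|z|=r$ is less than $1/2$. So $G$ has negative mean on every such circle, and the claim follows. By compactness $\max\bar G<0$, and \eqref{riemann} gives the second bound.

Finally, $m=\log(1+Rh)$ is a concave function of $h$. Therefore
$$m(l+k)-m(l)\le\frac{w(l)}{h(l)}\big(h(l+k)-h(l)\big)\qquad\text{for }l+k\neq0,$$
while $a_{k,l}=0$ if $l+k=0$. Thus $\cA_Nm\le(w/h)\cA_Nh$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{lem-bracket}
There is an absolute constant $C_1$ such that, for all $N\geq1$,
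$$\theta_N^2\sum_{k\in I_N}|\Gamma_k(\rho)|^2\le C_1\nu\|\rho\|^2D_N(\rho).$$
\end{lemma}

\begin{proof}
The modulus of the summand in $\Gamma_k$ is invariant under $l\mapsto-l-k$. We may therefore restrict the sum to $|l|\le|l+k|$, at the cost of a factor $2$. By \eqref{m1} and $|a_{k,l}|\le|l|$, for $k\in I_N$,
$$|\Gamma_k(\rho)|\le2\sum_l|l|\log\Big(1+\frac N{|l|}\Big)w(l)\,|\hat\rho(l)|\,|\hat\rho(l+k)| .$$
Call $\Gamma_k'$ and $\Gamma_k''$ the parts of the right-hand side with $|l|>N$ and $|l|\le N$.

In $\Gamma'_k$ we use $|l|\log(1+N/|l|)\le N$, $w\le1$ and the Cauchy--Schwarz inequality. This gives $(\Gamma'_k)^2\le4\|\rho\|^2D_N(\rho)$, which suffices because $\theta_N^2\,\#I_N=4\nu$.

For $\Gamma''_k$ we use Young's convolution inequality and $\log(1+x)\le\sqrt x$:
\begin{align*}
\sum_k(\Gamma''_k)^2&\le4\|\rho\|^2\Big(\sum_{l\in I_N}\sqrt{\frac N{|l|}}\ |l|\,w(l)|\hat\rho(l)|\Big)^2\\
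&\le4\|\rho\|^2D_N(\rho)\sum_{l\in I_N}\frac N{|l|}\le CN^2\|\rho\|^2D_N(\rho).
\end{align*}
This suffices because $\theta_N^2\le2\nu N^{-2}$.
\end{proof}

The duration $T$ of a kick is not a stopping time, and it could favor the rare paths which unmix the vorticity. We therefore need a bound which holds at all times simultaneously.

\begin{proposition}\label{prop-monotone}
Let $\zeta\in X$ and $N\geq1$, and let $S\le1$ be a stopping time for $V^N$. There is a random variable $Y_S\ge0$ with $\E Y_S\le C$ such that, almost surely, for all $s\in[S,1]$,
$$Q(\rho_s)-Q(\rho_S)\le Y_S-{\bf 1}_{\{N\ge N_*\}}\,\frac{c_0\nu}2\int_S^sD_N(\rho_r)\,\d r .$$
\end{proposition}

\begin{proof}
By the two lemmas, $Q_{\cA_1m}(\rho)\le C$ and $\d\<M'\>\le C\,\d s$. By Doob's inequality, these terms of \eqref{dQ} contribute a supremum with bounded expectation. If $N<N_*$, the same holds for the other two terms.

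Let $N\ge N_*$, put $b=c_0/(2C_1Z)$, and let $\tilde M_s=M_s-M_{s\wedge S}$. The lemmas give
$$\int_S^sQ_{\cA_Nm}(\rho_r)\,\d r+\tilde M_s\le-\frac{c_0\nu}2\int_S^sD_N(\rho_r)\,\d r+\big(\tilde M_s-b\<\tilde M\>_s\big).$$
The process $\exp(2b\tilde M-2b^2\<\tilde M\>)$ is a positive supermartingale starting from $1$. Hence
$$\P\Big(\sup_s\big(\tilde M_s-b\<\tilde M\>_s\big)\ge y\Big)\le e^{-2by},$$
and this supremum has expectation at most $1/(2b)$.
\end{proof}

\section{Convergence to minimal flows}\label{sec5}

We show that the noise lowers $Q$ by a large amount within any fixed time. We then show that, away from $\cM$, a kick lasts for a fixed time with a probability bounded below.

\subsection{Decrease of the functional}

We compare $\rho$ with its scaling limit. Let $\bar S_s\zeta$ be the variational solution \cite{LR} of the linear parabolic equation
\begin{equation}\label{limit}
\d\bar\rho=2\nu\Delta\bar\rho\,\d s-\theta_1\sum_{k\in I_1}\sigma_k\cdot\nabla\bar\rho\,\d B^k,\qquad\bar\rho_0=\zeta .
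\end{equation}
Part (iii) of the next lemma is a version of the limit theorem in \cite{Gal,FGL,FGL2}.

\begin{lemma}\label{lem-limit}
Let $\|\zeta\|^2\le Z$, $0<s\le1$ and $K>0$. Then
\begin{itemize}
\item[\rm(i)] $\|\bar S_s\zeta\|\le e^{-\nu s}\|\zeta\|$ almost surely;
\item[\rm(ii)] $\E\|\bar S_s(\zeta-P_K\zeta)\|^2\le C/(sK)$;
\item[\rm(iii)] $\E\|P_K(\rho_s-\bar S_s\zeta)\|^2\le8ZK^2N^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{identities}, solutions of \eqref{limit} satisfy $\d\|\bar\rho\|^2=-2\nu\|\nabla\bar\rho\|^2\,\d s$. This gives (i).

By It\^o's formula and Lemma \ref{lem-drift},
$$\frac{\d}{\d s}\E Q_h(\bar\rho)=\E Q_{\cA_1h}(\bar\rho)-2\nu\,\E Q_{|l|}(\bar\rho)\le C\,\E Q_h(\bar\rho)-2\nu\,\E\|\bar\rho\|^2 .$$
Since $\|\bar\rho_s\|$ is nonincreasing, integration gives $s\,\E\|\bar\rho_s\|^2\le CQ_h(\bar\rho_0)$. For $\bar\rho_0=\zeta-P_K\zeta$ we have $Q_h(\bar\rho_0)\le Z/K$, and (ii) follows.

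For (iii), let $v_l(s)$ be the second moment of the $l$-th Fourier coefficient of $\rho_s-\bar S_s\zeta$, and let $\bar v=\sup_{l,s}v_l(s)\le4Z$. Subtracting \eqref{limit} from \eqref{ito} and using \eqref{identities}--\eqref{identities2}, we get
\begin{align*}
\dot v_l&=-4\nu|l|^2v_l+\theta_1^2\sum_{k\in I_1}a_{k,l}^2v_{l+k}+\theta_N^2\sum_{k\in I_N}a_{k,l}^2\,\E|\hat\rho(l+k)|^2\\
&\le|l|^2\big(-4\nu v_l+2\nu\bar v+\theta_N^2Z\big).
\end{align*}
As $v_l(0)=0$, it follows that $v_l\le\bar v/2+\theta_N^2Z/(4\nu)$. Hence $\bar v\le Z/N^2$. There are at most $8K^2$ modes with $0<|l|\le K$, which proves (iii).
\end{proof}

\begin{proposition}\label{prop-drop}
Given $s_0,p\in(0,1)$, there are $c>0$, $\bar N$ and $\bar J$ such that, for all $\zeta\in X$, $N\ge\bar N$ and $J\ge\bar J$,
$$\P\Big(\min_{s\le s_0}Q(\rho_s)\le Q(\zeta)-c\,(N^2\wedge J)\Big)\ge1-\frac p2 .$$
\end{proposition}

\begin{proof}
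Let $\gamma=(1-e^{-\nu s_0})\cE_0/4$. We shall choose $K$ large and $\eta\in(0,1)$ small. If $K^2\ge Z/\cE_0$, then \eqref{tail} gives $\|P_K\zeta\|^2\ge\cE_0$. So by Lemma \ref{lem-limit}(i), for $s\in[s_0/2,s_0]$,
$$\|\bar S_sP_K\zeta\|^2\le\|P_K\zeta\|^2-4\gamma .$$
Let $r_s=P_{\eta N}(\rho_s-\bar S_sP_K\zeta)$. Both $\rho_s$ and $\bar S_sP_K\zeta$ have norm at most $\sqrt Z$. Hence, on the same interval,
\begin{equation}\label{low}
\|P_{\eta N}\rho_s\|^2\le\|P_K\zeta\|^2-4\gamma+2\sqrt Z\,\|r_s\| .
\end{equation}
By parts (ii) and (iii) of the lemma, $\E\|r_s\|^2\le C\big((s_0K)^{-1}+\eta^2\big)$. By Markov's inequality we can fix $K$ and $\eta$, independently of $N$ and $\zeta$, so that the event
$$\Omega_1=\Big\{\frac2{s_0}\int_{s_0/2}^{s_0}2\sqrt Z\,\|r_s\|\,\d s\le\gamma\Big\}$$
has probability at least $1-p/4$.

Take $\bar J=Z\log K/\gamma$. For $J\ge\bar J$, \eqref{m2} gives
$$Q(\zeta)\ge J\big(\|P_K\zeta\|^2-\gamma\big),\qquad Q(\rho_s)\le J\|P_{\eta N}\rho_s\|^2+\frac{2J}{\eta^2N^2}D_N(\rho_s).$$
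We insert \eqref{low} and average over $s\in[s_0/2,s_0]$. On $\Omega_1$ this yields
$$\min_{s\le s_0}Q(\rho_s)-Q(\zeta)\le J\Big(-2\gamma+\frac4{s_0\eta^2N^2}\int_0^{s_0}D_N(\rho_s)\,\d s\Big).$$
If the integral is at most $\gamma s_0\eta^2N^2/4$, the right-hand side is at most $-\gamma J$. Otherwise, for $N\ge N_*$, Proposition \ref{prop-monotone} gives
$$Q(\rho_{s_0})-Q(\zeta)\le Y_0-2c_1N^2,\qquad c_1=c_0\nu\gamma s_0\eta^2/16 .$$
For large $N$ we have $\P(Y_0>c_1N^2)\le p/4$. The claim follows with $c=\gamma\wedge c_1$.
\end{proof}

\subsection{Duration of the kicks}

Call $(g_r)_{0\le r\le1}$ an \emph{admissible path} if it is the flow of $\sum_{k\in I_1}\dot b^k_r\sigma_k$ for some piecewise linear $b:[0,1]\to\R^4$. Let $\Psi_s$ be the stochastic flow of the first sum in \eqref{noise}. We use the support theorem for stochastic flows \cite[Section 5.7]{Kun} in the following form: for every admissible path and all $s_*,\eta>0$,
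\begin{equation}\label{support}
\P\Big(\sup_{0\le r\le1}\|\Psi_{rs_*}-g_r\|_{C^2}<\eta\Big)>0 .
\end{equation}
Here the maps are lifted to $\R^2$. The next lemma extends this to the full noise, uniformly in $N$.

\begin{lemma}\label{lem-steer}
For every admissible path and every $\eta>0$, there are $s_*\in(0,1/2]$, $p_*>0$ and $\bar N$ such that, for all $\zeta\in X$ and $N\ge\bar N$,
$$\P\Big(\sup_{0\le r\le1}\|\rho_{rs_*}-\zeta\circ g_r^{-1}\|_{-1}\le\eta\Big)\ge p_* .$$
\end{lemma}

\begin{proof}
Let $L=1+\sup_r(\|Dg_r\|_\infty+\|D^2g_r\|_\infty)$. Let $S$ be the first time at which $\|D\Psi_s\|_\infty+\|D^2\Psi_s\|_\infty\ge L$, or $S=1$ if this does not happen before time $1$. For $0<|l|\le K$, put $\phi_s=e^{-il\cdot\Psi_s^{-1}}$. Then
$$\d\phi=\nu\Delta\phi\,\d s-\theta_1\sum_{k\in I_1}\sigma_k\cdot\nabla\phi\,\d B^k .$$
Since $\Psi_s$ has Jacobian one, $\|\phi_s\|_{C^2}\le C_{K,L}$ for $s\le S$.

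Apply the product rule to $\<\rho_s,\phi_s\>$, using \eqref{ito}. The terms in $\d B^k$ cancel, and by \eqref{identities} the covariation is $-2\nu\<\rho,\Delta\phi\>\,\d s$. Hence
$$\widehat{\rho_s\circ\Psi_s}(l)-\hat\zeta(l)=\nu\int_0^s\<\rho_r,\Delta\phi_r\>\,\d r+M^l_s,\qquad
M^l_s=\theta_N\sum_{k\in I_N}\int_0^s\<\rho_r\nabla\phi_r,\sigma_k\>\,\d W^k_r .$$
The $\sigma_k$ are orthonormal, so Bessel's and Doob's inequalities give
\begin{equation}\label{small}
\E\sup_{s\le S}|M^l_s|^2\le C_{K,L}N^{-2}.
\end{equation}
For $s\le S$, duality gives $\|f\circ\Psi_s^{-1}\|_{-1}\le L\|f\|_{-1}$. We apply this to $f=\rho_s\circ\Psi_s-\zeta$ and use \eqref{tail}:
$$\|\rho_s-\zeta\circ\Psi_s^{-1}\|_{-1}\le\frac{2L\sqrt Z}K+C_{K,L}\Big(s+\max_{0<|l|\le K}|M^l_s|\Big).$$
The $l$-th Fourier coefficient of $\zeta\circ\Psi_s^{-1}-\zeta\circ g_r^{-1}$ is at most $\sqrt Z\,|l|\,\|\Psi_s-g_r\|_\infty$ in modulus. So \eqref{tail} also gives
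$$\|\zeta\circ\Psi_s^{-1}-\zeta\circ g_r^{-1}\|_{-1}\le\frac{2\sqrt Z}K+C_K\|\Psi_s-g_r\|_\infty .$$

Choose $K$ so that $2(L+1)\sqrt Z/K\le\eta/4$, and then $s_*$ so that $C_{K,L}s_*\le\eta/4$. By \eqref{support}, there is an event on which $S>s_*$ and $C_K\sup_r\|\Psi_{rs_*}-g_r\|_\infty\le\eta/4$. Its probability $2p_*$ is positive and does not depend on $N$ or $\zeta$. By \eqref{small}, for large $N$ the martingale term is at most $\eta/4$ on $[0,S]$, outside an event of probability $p_*$. This proves the lemma.
\end{proof}

\begin{proposition}\label{prop-accept}
For every $\eps>0$ there are $s_0,p\in(0,1)$ and $\bar N$ such that a kick of order $N\ge\bar N$, applied to any $\zeta\in X_\eps$, satisfies $\P(T\ge s_0)\ge p$.
\end{proposition}

\begin{proof}
The set $X_\eps$ is compact, so it is enough to prove the claim in a neighborhood of each $\zeta_*\in X_\eps$. Since $\cE(\zeta_*)\ge\cE_0$ and $\zeta_*\notin\cM$, we have $\cE^*(\zeta_*)>\cE_0$. By Lemma \ref{lem-dense}, there is an admissible path with
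$$\cE(\zeta_*\circ g_{1/2}^{-1})<\cE_0<\cE(\zeta_*\circ g_1^{-1}).$$
If $\delta>0$, there is also a nontrivial closed interval $I\subset[1/2,1]$ on which $\cE(\zeta_*\circ g_r^{-1})\in(\cE_0,\cE_0+\delta)$. The maps $\zeta\mapsto\zeta\circ g_r^{-1}$ are uniformly Lipschitz for $\|\cdot\|_{-1}$. Hence, for $\zeta$ near $\zeta_*$ and $\eta$ small, these strict inequalities remain true for $\cE(\rho_{rs_*})$ on the event of Lemma \ref{lem-steer}.

Under rule (a), the energy then equals $\cE_0$ at some time in $[s_*/2,s_*]$. So $T\ge s_*/2$ whenever $\tau\ge s_*$. Under rule (b), $T=\tau\ge s_*/2$ whenever $\tau\in s_*I$. Since $\tau$ is independent of the noise, the claim follows.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proposition}\label{prop-kick}
For every $\eps>0$ there are $c,C>0$ such that, for all $\zeta\in X$, $N\ge1$ and $R\ge2$, a kick of order $N$ satisfies
$$\E Q(\rho_T)-Q(\zeta)\le C-c\,(N^2\wedge J)\,{\bf 1}_{X_\eps}(\zeta).$$
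\end{proposition}

\begin{proof}
By Proposition \ref{prop-monotone}, we always have $Q(\rho_T)-Q(\zeta)\le Y_0$. This settles the case $\zeta\notin X_\eps$. After enlarging $C$, it also settles the case in which $N$ or $J$ is below a fixed threshold.

In the remaining case, take $s_0,p$ from Proposition \ref{prop-accept}, and then $c$ from Proposition \ref{prop-drop}. Let
$$S=1\wedge\inf\big\{s:Q(\rho_s)\le Q(\zeta)-c\,(N^2\wedge J)\big\}.$$
The event $A=\{S\le s_0\le T\}$ has probability at least $p/2$. On $A$ we have
$$Q(\rho_T)-Q(\zeta)\le-c\,(N^2\wedge J)+Y_S .$$
Therefore $\E Q(\rho_T)-Q(\zeta)\le\E Y_0+\E Y_S-\frac{cp}2(N^2\wedge J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\zeta_n=\xi_{t_n-}$, and let $\mathcal F_n$ be generated by $t_1,\dots,t_n$ and the first $n-1$ kicks. The $n$-th kick uses randomness independent of $\mathcal F_n$, and so does the next waiting time, which has mean $1/\lambda$. Propositions \ref{prop-kick} and \ref{prop-euler} give
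$$\E\big[Q(\zeta_{n+1})-Q(\zeta_n)\,\big|\,\mathcal F_n\big]\le C-c\,\E[N_n^2\wedge J]\,{\bf 1}_{X_\eps}(\zeta_n),$$
where $c$ and $C$ do not depend on $J$.

Fix $J$, so that $0\le Q\le JZ$ on $X$. The sum of the first $n$ increments of $Q(\zeta_j)$ is bounded. It differs from the sum of their conditional expectations by a martingale with bounded increments, which is almost surely $o(n)$. Therefore, almost surely,
$$\limsup_{n\to\infty}\frac1n\sum_{j=1}^n{\bf 1}_{X_\eps}(\zeta_j)\le\frac{C}{c\,\liminf_n\E[N_n^2\wedge J]}.$$
Letting $J\to\infty$ along a sequence, we may replace the right-hand side by $C/(c\Lambda)$.

To pass to continuous time, note that
$$\sum_{t_n\le t}{\bf 1}_{X_\eps}(\xi_{t_n-})-\lambda\int_0^t{\bf 1}_{X_\eps}(\xi_s)\,\d s$$
is the integral of a bounded predictable process against the compensated Poisson process. It is thus almost surely $o(t)$. Since $t_n/n\to1/\lambda$, we obtain \eqref{main}.

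Let $\Lambda=\infty$. Almost surely, each set $\{t:\xi_t\in X_{1/j}\}$, $j\geq1$, has density zero. A diagonal argument gives a set $\cT$ of density one along which the $\|\cdot\|_{-1}$-distance from $\xi_t$ to $\cM$ tends to zero. The velocities of the elements of $\cC(\xi_0)$ are bounded in $W^{1,q}$ for every $q<\infty$. So \eqref{main2} follows by interpolation.
\end{proof}

\section{Consequences of the relaxation theorem}\label{sec6}

\subsection{The dual cascade}

The energy and the enstrophy are both conserved, and they move in opposite directions.

\begin{corollary}\label{cor-cascade}
Let $\Lambda=\infty$, and let $\cT$ be as in Theorem \ref{thm-main}. The following statements hold almost surely.
\begin{itemize}
\item[\rm(i)] With an absolute constant $c>0$,
$$\liminf_{t\to\infty,\ t\in\cT}\ \cE(P_1\xi_t)\ge\frac{c\,\cE_0}{\log(Z/\cE_0)}.$$
\item[\rm(ii)] If $\xi_0\notin\cM$, there is a deterministic $d>0$ such that, for every $K$,
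$$\liminf_{t\to\infty,\ t\in\cT}\ \|\xi_t-P_K\xi_t\|^2\ge d .$$
In particular, the orbit is not precompact in $L^2$, and $\|\xi_t\|_{H^s}\to\infty$ along $\cT$ for every $s>0$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Let $\zeta\in\cM$, and put $a=\max_{|k|=1}|\hat\zeta(k)|$ and $K^2=Z/\cE_0\ge2$. By Theorem \ref{thm-shape}(iv),
$$2\cE_0\le a^2\sum_{0<|l|\le K}|l|^{-2}+\frac Z{K^2}\le Ca^2\log(Z/\cE_0)+\cE_0 .$$
Since $\cE(P_1\zeta)\ge a^2$, the claim follows from \eqref{main2}.

(ii) By compactness, the $L^2$-norm attains its maximum on $\cM$ at some $\zeta$. Suppose that $\|\zeta\|^2=Z$. Then $\zeta$ is a strong limit of rearrangements of $\xi_0$, so $\zeta\in\cR(\xi_0)$. This gives $\cE^*(\xi_0)=\cE_0$, contrary to the assumption. Hence $d=Z-\|\zeta\|^2>0$. By \eqref{main2}, $\limsup\|P_K\xi_t\|^2\le Z-d$ along $\cT$, whereas $\|\xi_t\|^2=Z$ for all $t$.
\end{proof}

For example, if $\xi_0$ is supported on wave numbers comparable to a large $K_0$, then a fraction at least $c/\log K_0$ of the energy reaches the four gravest modes. Part (ii) is the loss of compactness which \v Sver\'ak conjectured for generic solutions of the Euler equations, see \cite{DE}. For the perturbed dynamics it holds for every datum which is not already a minimal flow.

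\subsection{Stationary measures}

If the $N_n$ have a common law, then the dynamics is a time-homogeneous Markov process on $X$. One might expect it to have a microcanonical equilibrium with persistent fluctuations. The next result excludes this when $\Lambda=\infty$.

\begin{corollary}
Every invariant probability measure $\mu$ on $X$ satisfies $\mu(X_\eps)\le C_\eps/\E N_1^2$. If $\E N_1^2=\infty$, then $\mu$ is concentrated on steady dipoles and jets.
\end{corollary}

\begin{proof}
The proof of \eqref{main} applies, with the same constant, to every initial state in $X$. Start the process from $\mu$. The time average in \eqref{main} has expectation $\mu(X_\eps)$ for every $t$, and Fatou's lemma gives the bound. The second assertion follows because $\cM$ is closed.
\end{proof}

\subsection{Further discussion}

Our argument leaves two limitations. The first is that exact relaxation requires $\Lambda=\infty$. Near $\cM$ the kicks become short or rare, and a noise with finitely many modes then no longer dominates the bound of Proposition \ref{prop-euler}.

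\begin{problem}
Does \eqref{main2} hold when $N_n\equiv N$ is fixed?
\end{problem}

The second is the exceptional set of times. During a long period without effective kicks, we cannot exclude that the Euler flow brings small-scale enstrophy back. For the same reason we obtain convergence to the set $\cM$, and not to one of its elements.

\begin{problem}
If $\Lambda=\infty$, does $\xi_t$ converge weakly as $t\to\infty$, up to translations, to a single minimal flow? If so, how is its law related to the entropy maximizers of \cite{Mil,RS}?
\end{problem}

\end{document}
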